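\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{\textbf{Load-Driven Nested Tessellations and\\ Binary Space Partitions of Boxes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A binary space partition for a family of disjoint objects in $\R^d$ is a nested tessellation each of whose cells meets at most one object. Its worst-case size for $n$ axis-parallel boxes is determined in every dimension, up to a power of $\log n$. The size is $n^{\tau_d}$, where $\tau_d\sim\sqrt d$ is the largest fractional matching number of an intersecting family of subsets of $\{1,\ldots,d\}$. The exponent is also found for boxes of any prescribed dimension. The lower bounds allow cuts in arbitrary directions and are super-quadratic for $d\geq 7$. The upper bound comes from a recursive split dynamics in which each cell is divided according to its own re-scaled content, and which is analyzed along a randomly picked branch. For boxes forming a tiling and axis-parallel cuts, the exponent is shown to be $d^{1/2-o(1)}$.
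\end{abstract}

\section{Introduction}

Dividing space by a hyperplane and continuing separately in both parts is one of the basic constructions of geometry. Its outcome is called a nested tessellation in stochastic geometry and a binary space partition, or BSP, in computational geometry. In the latter field the division goes on until $n$ given disjoint objects have been separated, and one asks how many cells this may require. Paterson and Yao \cite{PY90} showed that $O(n^{d-1})$ cells suffice for $(d-1)$-simplices in $\R^d$, $d\geq3$. For axis-parallel objects they found the orders $n$ in the plane and $n^{3/2}$ in $\R^3$, see \cite{PY92}. Dumitrescu, Mitchell and Sharir \cite{DMS} proved the bound $O(n^{d/(d-k)})$ for axis-parallel boxes of dimension $k<d$ and showed that it is sharp if $k<d/2$. For $k\geq d/2$ disjointness becomes a real restriction. They obtained the order $n^{5/3}$ for $k=2$, $d=4$, and the higher dimensions remained open. For boxes forming a tiling, Hershberger, Suri and T\'oth \cite{HST} gave the upper bound $O(n^{(d+1)/3})$ and lower bounds whose exponents tend to the golden ratio. Thus the known upper exponents grow linearly with $d$, whereas, to our knowledge, no family of disjoint boxes or simplices was known to need more than quadratically many cells in any dimension; compare the survey \cite{Toth}. The recent papers \cite{BKKK,GRR} concern the companion problem, in which objects hit by a cut are discarded.

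Our approach resembles the shape-driven tessellations of Schreiber and Th\"ale \cite{ST}. There, each cell is split by a rule which sees only that cell, up to scaling. The tessellation is then studied through a single cell which is alternately dilated and replaced by one of its two parts. Our scheme is similar in form, with a different meaning of shape. The shape of a cell will be a vector of loads, which records in which coordinate directions the boxes meeting the cell end inside it. The loads are dilated as time passes, and a cell is split when one of them becomes too large. Disjointness forces the sets of directions occurring in a cell to intersect pairwise, and this limits the rate at which cells multiply.

The purpose of this paper is to show that the resulting rate is the true one. We obtain the exponent of the worst-case size for all $k$ and $d$. For full-dimensional boxes it is asymptotic to $\sqrt d$, so that neither the earlier upper nor the earlier lower exponents had the right order. We use several ideas from other areas. Volume arguments for convex partitions go back to Chazelle \cite{Chazelle}, and weighted median cuts among boxes appear in Chan's work \cite{Chan}. Products with fractional exponents, and their behavior under H\"older's inequality, are borrowed from the theory of relational joins \cite{AGM,NPRR}. Our tilings rest on the pointer functions of \cite{GPW,AKK}.

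Section \ref{secNested} fixes the terminology and defines the exponents. Section \ref{secLoad} introduces the split dynamics and contains the main results together with examples. The lower bounds are proved in Section \ref{secGeometry} and the upper bound in Section \ref{secProof}. Values of the exponents are computed in the Appendix.

\section{Nested Tessellations, Boxes and Intersecting Families}\label{secNested}

Throughout, $d\geq2$ and $0\leq k\leq d$ are fixed, $[d]:=\{1,\ldots,d\}$, and logarithms have base $2$. A \textbf{box} is a set $B=I_1\times\cdots\times I_d$, where each $I_i$ is a bounded open interval or a single point. A point is regarded as its own endpoint. The dimension of $B$ is the number of factors which are intervals. Since boxes are relatively open, disjoint boxes may touch.

A \textbf{BSP} for a finite family $\mathcal B$ of pairwise disjoint sets is a finite collection of open convex cells with the following two properties.
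\begin{description}
\item{\bf [Nested structure]} It arises from the single cell $\R^d$ by repeatedly replacing a cell $c$ with the two open parts $c^-$ and $c^+$ into which a hyperplane divides it.
\item{\bf [Separation]} Each of the final cells meets at most one member of $\mathcal B$.
\end{description}
Its \textbf{size} is the number of final cells, and its \textbf{height} is the largest number of ancestors of a cell. It is \textbf{orthogonal} if all hyperplanes have the form $\{x_i=a\}$. In that case every cell is a product $c=J_1\times\cdots\times J_d$ of open intervals, possibly unbounded.

For such a cell $c$ and a box $B$ meeting it, put
$$E(B,c):=\{(i,a):\ a\text{ is an endpoint of }I_i\text{ and }a\in J_i\}.$$
The \textbf{type} of $B$ in $c$ is the set of directions $i$ occurring in $E(B,c)$. If $i$ is not in the type, then $J_i$ meets $I_i$ and contains none of its endpoints, whence $J_i\subseteq I_i$. We call $B$ \textbf{active} in $c$ if it meets $c$ and its type is non-empty. A box which meets $c$ without being active contains $c$. Hence a cell without active boxes meets at most one member of a disjoint family.

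Types are subject to two restrictions. First, the type of a box of dimension at most $k$ has at least $d-k$ elements. Second, suppose that disjoint boxes $B$ and $B'$ both meet $c$. Then $I_i\cap I_i'=\emptyset$ for some $i$. Both sets meet $J_i$, so neither contains it, and $i$ belongs to both types. Let us call a family $\mathcal H$ of non-empty subsets of $[d]$ \textbf{admissible} if any two members intersect and each has at least $d-k$ elements. For disjoint boxes of dimension at most $k$ we have shown:
\begin{equation}\label{eqAdm}
\text{the types of the boxes active in a cell form an admissible family.}
\end{equation}

Let $\mathcal A$ be the family of all non-empty subsets of $[d]$. For $y\in[0,\infty)^{\mathcal A}$ write
$$y(i):=\sum_{A\ni i}y_A,\qquad |y|:=\sum_{A\in\mathcal A}y_A .$$
The vector $y$ is a \textbf{fractional matching} if $y(i)\leq1$ for all $i\in[d]$. Our exponents are
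\begin{equation}\label{eqTau}
\tau_{d,k}:=\max\{|y|:\ y\text{ is a fractional matching with admissible support}\}
\end{equation}
and $\tau_d:=\tau_{d,d}=\tau_{d,d-1}$. Each $\tau_{d,k}$ is the largest of the values of finitely many linear programs. It is rational, at least $1$, and non-decreasing in $k$. The numbers $\tau_d$ are classical in the theory of hypergraphs and covering designs, see \cite{Furedi,Mills}. The following facts are known, and we include their short proof in the Appendix.

\begin{proposition}[Values of the exponents]\label{propTau}
We have $\tau_{d,k}=d/(d-k)$ for $k<d/2$. Moreover, $\tau_d\leq\sqrt d$, and $\tau_d/\sqrt d\to1$ as $d\to\infty$. If $d=q^2+q+1$ with a prime power $q$, then $\tau_d=d/(q+1)$. For $d\leq7$ and $k\geq d/2$ the exponent is given by
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
$d$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\
\hline
$\tau_{d,k}$ & $1$ & $3/2$ & $5/3$ & $9/5$ & $2$ & $7/3$\\
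\hline
\end{tabular}
\end{center}
\end{proposition}

\section{Load-Driven Tessellations}\label{secLoad}

\subsection{Loads and the Split Dynamics}\label{subsLoads}

Let $\mathcal B$ consist of at most $n$ disjoint boxes of dimension at most $k$. We use two parameters $\theta\geq1$ and $K\geq1$, to be chosen in Section \ref{secProof}. A box $B$ active in a cell $c$ receives the \textbf{weight} $\theta^{|E(B,c)|-2d}$, which lies between $\theta^{-2d}$ and $1$. For $A\in\mathcal A$ and $t=0,1,2,\ldots$ the \textbf{load} of type $A$ is
\begin{equation}\label{eqLoad}
\xi_A(c,t):=\frac{2^t}{n}\times\big(\text{total weight of the boxes of type $A$ in $c$}\big).
\end{equation}
The vector $\xi(c,t)=(\xi_A(c,t))_{A\in\mathcal A}$ plays the role of the re-scaled shape of $c$. Its support is admissible by (\ref{eqAdm}). A split acts on it as follows.

\begin{proposition}[Effect of a split]\label{propSplit}
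Let $c$ be split by $\{x_i=a\}$, and write $\xi=\xi(c,t)$ and $\xi^\pm=\xi(c^\pm,t)$. There are non-negative vectors $u^-$ and $u^+$ such that, for all $A\in\mathcal A$,
\begin{equation}\label{eqU}
u_A^\pm\leq\xi_A,\qquad\text{and}\qquad u_A^-+u_A^+\leq\xi_A\ \text{ if }i\in A,
\end{equation}
\begin{equation}\label{eqError}
u_A^\pm\ \leq\ \xi_A^\pm\ \leq\ u_A^\pm+\theta^{-1}\sum_{A'\in\mathcal A}\xi_{A'}.
\end{equation}
Given a type $A\ni i$ with $\xi_A>0$, the position $a\in J_i$ can be chosen so that $u_A^\pm\leq\xi_A/2$.
\end{proposition}

\noindent\textit{Proof.} A box active in $c^\pm$ is active in $c$, and $E(B,c^\pm)\subseteq E(B,c)$. Let $u_A^\pm$ be the contribution to $\xi_A^\pm$ of the boxes for which this inclusion is an equality. These boxes keep their type and weight. Every other box has its weight divided by at least $\theta$, which gives (\ref{eqError}). An endpoint in direction $i$ belongs to at most one of the two parts of $J_i$, which gives (\ref{eqU}).

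For the last claim, select for each box $B$ of type $A$ an endpoint $a_B\in J_i$ of $I_i$. Let $a$ be a weighted median among these numbers. A box of type $A$ contributes to $u_A^-$ only if $a_B<a$, and to $u_A^+$ only if $a_B>a$.\hfill$\Box$

\medskip
We call the split in the last claim a \textbf{median split} of type $A$ in direction $i$. Starting from the single cell $\R^d$ at time $0$, the tessellation evolves in stages $t=1,2,\ldots$.
\begin{description}
\item{\bf [Load-driven split dynamics]}
\begin{description}
\item{\bf [LD1]} At the start of stage $t$ all loads are doubled, in accordance with (\ref{eqLoad}).
\item{\bf [LD2]} As long as some cell $c$ has a type $A$ with $\xi_A(c,t)>K$, perform in $c$ a median split of type $A$. Its direction $i\in A$ is determined by $A$ and $\xi(c,t)$.
\end{description}
\end{description}
These rules are the counterpart of the continuous shrink dynamics in \cite{ST}. The choice of the direction is described in Subsection \ref{subsConstr}.

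\subsection{Main Results}

\begin{theorem}[Size of binary space partitions]\label{thmMain}
Let $d\geq2$, $0\leq k\leq d$ and $\tau=\tau_{d,k}$. There is a constant $C$, depending only on $d$, such that the following hold for all $n\geq2$.
\begin{itemize}
\item[(a)] Every family of at most $n$ disjoint boxes of dimension at most $k$ in $\R^d$ has an orthogonal BSP of size at most $Cn^\tau(\log n)^C$ and height at most $C\log n$.
\item[(b)] There is a family of at most $n$ disjoint $k$-dimensional boxes for which every orthogonal BSP has size at least $C^{-1}n^\tau$.
\item[(c)] There is a family of at most $n$ disjoint $k$-dimensional boxes for which every BSP, with hyperplanes in arbitrary directions, has size at least $C^{-1}(n/\log n)^\tau$. The same is true with $k$-simplices in place of boxes.
\end{itemize}
\end{theorem}

A \textbf{box tiling} is a finite family of disjoint $d$-dimensional boxes whose closures have the closure of a box as their union. Let $\beta_d$ be the infimum of all $\beta$ such that box tilings with $n$ members admit orthogonal BSPs of size $O(n^\beta)$.

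\begin{theorem}[Tilings]\label{thmTiling}
For $d\geq16$ we have
$$\sqrt d\;2^{-3\sqrt{\log d}}\ \leq\ \beta_d\ \leq\ \tau_d\ \leq\ \sqrt d .$$
\end{theorem}

\begin{remark}
Theorem \ref{thmMain} determines the exponent, but we do not know whether the logarithmic factors in the size bounds can be removed in general. In the cases settled in \cite{PY92,DMS} they are absent. For simplices in arbitrary position we obtain only a lower bound, and Theorem \ref{thmTiling} gives the growth of $\beta_d$ but not its value.
\end{remark}

\subsection{Examples}\label{subsExamples}

We list some extremal families together with optimal fractional matchings.
\begin{enumerate}
\item[(1)] If $k<d/2$, all sets of size $d-k$ together form an admissible family, and equal weights give $d/(d-k)$. For $d=3$ and $k=1$ this is the exponent $3/2$ of \cite{PY92}.
\item[(2)] For $d=4$ take $\{1,2\},\{1,3\},\{1,4\},\{2,3,4\}$ with weights $\frac13,\frac13,\frac13,\frac23$. This accounts for the exponent $5/3$ of \cite{DMS}.
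\item[(3)] For $d=5$ take $\{1,2\},\{1,3\},\{1,4,5\},\{2,3,4\},\{2,3,5\}$ with weights $\frac15,\frac15,\frac35,\frac25,\frac25$. Three-dimensional boxes in $\R^5$ thus have exponent $9/5$, while the general bound of \cite{DMS} gives $5/2$.
\item[(4)] For $d=6$ take $\{1,2,3\},\{1,4,5\},\{2,4,6\},\{3,5,6\}$, each with weight $\frac12$.
\item[(5)] For $d=q^2+q+1$ take the lines of a projective plane of order $q$, each with weight $1/(q+1)$. The Fano plane yields disjoint four-dimensional boxes in $\R^7$ all of whose BSPs have size $n^{7/3-o(1)}$ or more.
\end{enumerate}

\section{Geometry of the Extremal Families}\label{secGeometry}

In this section we prove parts (b) and (c) of Theorem \ref{thmMain} and the lower bound of Theorem \ref{thmTiling}. Here and below, $C_1,C_2,\ldots$ depend only on $d$.

\paragraph{Flats and the volume of a cell.}
Let $y$ attain the maximum in (\ref{eqTau}) and let $\mathcal H$ be its support. We may assume that $n$ is large, and we put $m:=\lfloor n/2^d\rfloor$. For each $A\in\mathcal H$ we shall choose a set $P_A\subset(0,1)^A$ of $m$ points, in such a way that all coordinates of all chosen points are distinct. Writing $\pi_A$ for the projection onto the coordinates in $A$, define
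$$B_{A,z}:=\{x\in(0,1)^d:\ \pi_A(x)=z\},\qquad A\in\mathcal H,\ z\in P_A .$$
These are at most $n$ boxes, of dimensions $d-|A|\leq k$. Any two of them prescribe different values for some coordinate, because the members of $\mathcal H$ intersect. So even their affine hulls are disjoint. We may therefore enlarge them slightly to disjoint boxes of dimension exactly $k$. Alternatively, we may enclose each in a simplex within its affine hull and enlarge these slightly to disjoint $k$-simplices. A BSP for the enlarged sets is also one for the $B_{A,z}$, and it is enough to consider the latter.

We use Finner's form \cite{Finner} of the Loomis--Whitney inequality: for every open set $G\subseteq(0,1)^d$ and every fractional matching $y$,
\begin{equation}\label{eqFinner}
\Vol_d(G)\leq\prod_{A}\Vol_{|A|}(\pi_AG)^{y_A}.
\end{equation}
The inequality is usually stated with $y(i)=1$ for all $i$. The present version follows by adding weight to singletons, whose projections have length at most $1$.

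Let $G$ be the intersection of a final cell with $(0,1)^d$. It meets $B_{A,z}$ precisely if $z\in\pi_AG$. Hence the open convex set $\pi_AG$ contains at most one point of $P_A$. If there is such a point, we cut $\pi_AG$ by an axis-parallel hyperplane through it. Up to a null set, $\pi_AG$ thus consists of at most two open convex sets avoiding $P_A$. For an orthogonal BSP these sets are boxes. If all of them have volume at most $\varepsilon$, then (\ref{eqFinner}) gives $\Vol_d(G)\leq(2\varepsilon)^\tau$. The cells cover the unit cube up to a null set, so that
\begin{equation}\label{eqCount}
\text{the size of the BSP is at least }(2\varepsilon)^{-\tau}.
\end{equation}

\paragraph{The orthogonal case.}
By \cite{RT}, for every $s\leq d$ and every $m$ there are $m$ points in $[0,1]^s$ which meet each open box in $[0,1]^s$ of volume greater than $C_1/m$. Take such a set for every $A\in\mathcal H$. Move each coordinate by less than $1/m$, so that all coordinates become distinct and lie in $(0,1)$. If an open box avoids the new points, then shortening each of its sides by $1/m$ at both ends gives a possibly empty box avoiding the old ones. This reduces the volume by at most $2d/m$. Hence (\ref{eqCount}) applies with $\varepsilon=(C_1+2d)/m$, which proves (b).

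\paragraph{The case of arbitrary directions.}
Now let all points be independent and uniformly distributed. Their coordinates are almost surely distinct. Open ellipsoids in $\R^s$ have finite VC-dimension. By the $\varepsilon$-net theorem \cite{HW}, with probability at least $1/2$ the set $P_A$ therefore meets every open ellipsoid in $(0,1)^A$ of volume at least $C_2(\log m)/m$. By independence, this happens for all $A\in\mathcal H$ with positive probability. By John's theorem, a bounded open convex set in $\R^s$ contains an open ellipsoid having at least $s^{-s}$ times its volume. Hence (\ref{eqCount}) applies with $\varepsilon=d^dC_2(\log m)/m$, which proves (c).

The nested structure was not used here. The bound holds for every decomposition of the cube into convex sets whose interiors meet at most one object each.

\paragraph{Evasive functions with short patterns.}
A tiling is itself such a decomposition, so Theorem \ref{thmTiling} needs another argument. We use a variant over large alphabets of the iterated pointer construction of Ambainis, Kokainis and Kothari \cite{AKK}, which builds on \cite{GPW}. We give it in full because we need the exact number of variables.

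Let $\Sigma$ be a finite alphabet and $f:\Sigma^N\to\{0,1\}$. A \textbf{pattern} of length $\ell$ is a set of words obtained by prescribing the letters at $\ell$ positions. We say that $f$ has \textbf{parameters} $(N,u,v)$ if the following conditions hold.
\begin{description}
\item{\bf [P1]} There is a partition $\mathcal P$ of $\Sigma^N$ into patterns of length at most $v$, on each of which $f$ is constant. Those with value $1$ have length at most $u$.
\item{\bf [P2]} Every word with $f=0$ lies in a pattern of length at most $u$ on which $f=0$. This pattern need not belong to $\mathcal P$.
\item{\bf [P3]} In whatever order the positions are queried, an adversary can answer the first $N-1$ queries so that the last letter can still produce either value of $f$.
\end{description}
Given such an $f$ and an integer $q\geq2$, we construct a function $g$ with parameters
\begin{equation}\label{eqParameters}
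(q^2N,\ 2qu,\ q^2u+qv).
\end{equation}
Arrange $q^2N$ positions in $q$ columns, each made of $q$ blocks of $N$ positions. A new letter has two components: a letter of $\Sigma$, and a possibly empty set of at most $qu$ positions. We apply $f$ and $\mathcal P$ to the first components in a block. A column is \textit{true} if $f=1$ on all its blocks, and \textit{false} otherwise. The \textit{witness} of a true column is the set of positions prescribed by the members of $\mathcal P$ containing its blocks. It has at most $qu$ elements. The \textit{pointer} of a true column is the first non-empty second component found on its witness, or the empty set if there is none. We put $g=1$ if there is a true column such that the letters at the positions in its pointer force all other columns to be false. Otherwise $g=0$.

To verify [P1], consider first a word with $g=1$. It has exactly one true column. Prescribe the letters on the witness and on the pointer of this column. All words of the resulting pattern have $g=1$, with the same true column, witness and pointer. These patterns therefore partition $g^{-1}(1)$, and their length is at most $2qu$.

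To partition $g^{-1}(0)$, go through the blocks of each column in order, stopping after the first one with $f=0$ or at the end of the column. In each block visited, prescribe the full letters at the positions prescribed by its member of $\mathcal P$. If exactly one column is true, also prescribe the letters on its pointer. This partitions all words into patterns on which $g$ is constant. Their length is at most $q((q-1)u+v)+qu=q^2u+qv$. We keep those with value $0$.

For [P2], take a word with $g=0$. If no column is true, apply [P2] for $f$ to one block in each column.  If some column is true, prescribe the letters on its witness and its pointer. On this pattern the column stays true, so no other column can cause $g=1$, and its own pointer continues to fail. In both cases the length is at most $2qu$.

For [P3], the adversary answers with empty second components and follows the strategy for $f$ in each block. When a block is completed, the adversary gives it the value $1$, unless the query also completes a column, in which case the value is $0$. At the very last query all other columns are false, and all other blocks of the current column have value $1$. Giving the last block the value $0$ yields $g=0$. If it gets the value $1$, then the last position lies in the witness, because its letter decides the value of $f$. As second component the adversary may list, by [P2] for $f$, at most $(q-1)u$ positions which force the other columns to be false. Then $g=1$. This proves (\ref{eqParameters}).

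The identity on $\{0,1\}$ has parameters $(1,1,1)$. By induction, $j$ applications of (\ref{eqParameters}) give a function with parameters
\begin{equation}\label{eqIterated}
(N,u,v)=\big(q^{2j},\ (2q)^j,\ q(2q)^j\big).
\end{equation}

\paragraph{The case of tilings.}
Let $f$ have the parameters (\ref{eqIterated}), and identify its alphabet with the residues modulo $\sigma:=|\Sigma|$. For an integer $m\geq1$, divide $(0,m\sigma)$ into the unit intervals $(r,r+1)$, the latter carrying the letter $r$ modulo $\sigma$. A pattern of $\mathcal P$ of length $\ell$ gives rise to $m^\ell$ boxes. In a prescribed coordinate we take any unit interval carrying the prescribed letter, and in a free coordinate we take $(0,m\sigma)$. Since $\mathcal P$ is a partition, these boxes form a box tiling of $[0,m\sigma]^N$. It has $n\leq\sigma^Nm^v$ members.

Consider an orthogonal BSP of this tiling. Mark in each unit interval a number which is not the position of any cut. Let $Q$ be one of the $m^N$ open cubes $\prod_i(\sigma z_i,\sigma z_i+\sigma)$ with $z_i\in\{0,\ldots,m-1\}$. Each word corresponds to one point of $Q$ with marked coordinates. The final cell containing this point determines its box, and hence the value of $f$. To locate this cell we descend through the BSP. At a cut $\{x_i=a\}$ we query the $i$-th letter if $a\in(\sigma z_i,\sigma z_i+\sigma)$, and otherwise the side is known without a query.

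By [P3] there is a word for which all $N$ letters are queried. In every direction $i$, its final cell has an endpoint in $(\sigma z_i,\sigma z_i+\sigma)$. So this cell has a vertex in $Q$. A cell has at most $2^N$ vertices, whence the size is at least $2^{-N}m^N$. Letting $m\to\infty$ gives $\beta_N\geq N/v$. For $d>N$ we multiply the tiling by $(0,1)^{d-N}$ and restrict any orthogonal BSP to a generic $N$-dimensional slice. Thus
$$\beta_d\geq N/v=q^{j-1}2^{-j}\qquad\text{whenever }d\geq q^{2j}.$$
For $d\geq16$ take $j=\lfloor\sqrt{\log d}\rfloor\geq2$ and $q=\lfloor d^{1/(2j)}\rfloor\geq2$. Then $q\geq\frac12d^{1/(2j)}$ and $d^{1/(2j)}\leq2^{\sqrt{\log d}}$. Consequently
$$\beta_d\geq\sqrt d\;d^{-1/(2j)}\,2^{-2j}\geq\sqrt d\;2^{-3\sqrt{\log d}}.$$

\section{The Construction and Proof of the Upper Bound}\label{secProof}

It remains to prove Theorem \ref{thmMain}(a). We define a function of the load vector which grows by a factor of at most $2^\tau$ under [LD1], and whose sum over the cells hardly grows under [LD2].

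\subsection{The Construction}\label{subsConstr}

The fractional matchings form a polytope in $[0,1]^{\mathcal A}$. Let $V$ be its finite set of vertices, and note that $0\in V$ and $|y|\leq d$ for $y\in V$. Choose $\gamma\in(0,1]$, depending only on $d$, such that for $y\in V$ each of the numbers $y_A$ and $1-y(i)$ is either $0$ or at least $\gamma$. The \textbf{potential} of $\xi\in[0,\infty)^{\mathcal A}$ is
$$\Psi(\xi):=\sum_{y\in V}\xi^y,\qquad\text{where }\ \xi^y:=\prod_{A\in\mathcal A}\xi_A^{y_A}\ \text{ and }\ 0^0:=1.$$
The vertex $0$ contributes $1$. A term $\xi^y$ vanishes unless the support of $y$ lies in that of $\xi$. For a load vector, every non-zero term therefore has $|y|\leq\tau$, by (\ref{eqAdm}). It follows that
\begin{equation}\label{eqScaling}
\Psi(\xi)\geq1\qquad\text{and}\qquad\Psi(2\xi)\leq2^\tau\Psi(\xi)
\end{equation}
for every load vector $\xi$. The next proposition supplies the direction of a split.

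\begin{proposition}[Choice of the direction]\label{propDirection}
If $\xi_A>K\geq1$, then there is an $i\in A$ such that
\begin{equation}\label{eqDirection}
\xi^y\leq K^{-\gamma/d}\,\Psi(\xi)\qquad\text{for all }y\in V\text{ with }y(i)<1.
\end{equation}
\end{proposition}

\noindent\textit{Proof.} Let $\mathcal H$ be the support of $\xi$. Let $\lambda$ be the maximum of $\sum_{A'\in\mathcal H}y_{A'}\log\xi_{A'}$ over the fractional matchings supported in $\mathcal H$. These form a face of the polytope, so the maximum is attained in $V$, and $2^\lambda\leq\Psi(\xi)$. By linear programming duality there are $p_1,\ldots,p_d\geq0$ with
$$\sum_{j=1}^dp_j=\lambda\qquad\text{and}\qquad\sum_{j\in A'}p_j\geq\log\xi_{A'}\quad\text{for all }A'\in\mathcal H.$$
In particular, $p_i\geq(\log K)/d$ for some $i\in A$. Let $y\in V$ satisfy $y(i)<1$. If $y$ is not supported in $\mathcal H$, then $\xi^y=0$. Otherwise
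$$\log\xi^y\leq\sum_{j=1}^dp_j\,y(j)\leq\lambda-p_i(1-y(i))\leq\lambda-\frac\gamma d\log K,$$
which is (\ref{eqDirection}).\hfill$\Box$

\paragraph{The parameters and the output.}
With $M:=2^d$ and $L:=\log n\geq1$ we set
\begin{equation}\label{eqChoice}
K:=L^{d/\gamma},\qquad\delta:=\frac{1}{16M}\big(L(3K)^d\big)^{-1/\gamma},\qquad\theta:=\frac{3MK}{\delta}.
\end{equation}
Let $T$ be the least integer with $2^T>K\theta^{2d}n$. Then
\begin{equation}\label{eqT}
2^T\leq C_3\,nL^{C_3}\qquad\text{and}\qquad T\leq C_3L.
\end{equation}
We run the {\bf [Load-driven split dynamics]} through the stages $1,\ldots,T$, always using a direction given by Proposition \ref{propDirection}. The cells present after stage $T$ are the output.

\subsection{Analysis of the Construction}

\paragraph{The length of a stage.}
At time $0$ all loads are at most $1\leq K$, and at the end of a completed stage they are at most $K$ by [LD2]. Each stage thus begins with loads at most $2K$. Follow a chain of successively nested cells within the stage, through at most $2M$ splits. If all loads of a cell are at most $3K$, then the last term of (\ref{eqError}) is at most $3MK/\theta=\delta$. By induction, after $r\leq2M$ splits all loads are at most $2K+r\delta\leq3K$.

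Along the chain, each split increases a load by at most $\delta$, and a median split of type $A$ replaces $\xi_A$ by at most $\xi_A/2+\delta$. Once a type has been selected twice, its load therefore stays below
$$\frac{2K}{4}+2M\delta\leq\frac K2+\frac18<K,$$
and it is not selected again. There are $M-1$ types, so the chain contains fewer than $2M$ splits. Thus every stage terminates, all loads remain at most $3K$, and the output has height at most $2MT\leq2MC_3\log n$.

A box active in a cell at time $T$ would cause a load of at least $2^T\theta^{-2d}/n>K$. Hence no output cell has an active box, and the output is an orthogonal BSP for $\mathcal B$.

\paragraph{The potential under a split.}
Consider a split of the construction, in direction $i$, with the notation of Proposition \ref{propSplit}. Let $y\in V$. If $y(i)=1$, then (\ref{eqU}) and H\"older's inequality give
\begin{align*}
(u^-)^y+(u^+)^y&\leq\prod_{A\not\ni i}\xi_A^{y_A}\,\Big(\prod_{A\ni i}(u_A^-)^{y_A}+\prod_{A\ni i}(u_A^+)^{y_A}\Big)\\
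&\leq\prod_{A\not\ni i}\xi_A^{y_A}\,\prod_{A\ni i}(u_A^-+u_A^+)^{y_A}\ \leq\ \xi^y.
\end{align*}
If $y(i)<1$, then (\ref{eqU}) and (\ref{eqDirection}) give
$$(u^-)^y+(u^+)^y\leq2\xi^y\leq\xi^y+\Psi(\xi)/L.$$

Next we pass from $u^\pm$ to $\xi^\pm$. We know that $u_A^\pm\leq\xi_A^\pm\leq u_A^\pm+\delta$ and $\xi_A^\pm\leq3K$. If $y_A>0$, then $\gamma\leq y_A\leq1$, so that
$$(\xi_A^\pm)^{y_A}-(u_A^\pm)^{y_A}\leq\delta^{y_A}\leq\delta^\gamma.$$
Replacing the factors of $(u^\pm)^y$ one at a time and using (\ref{eqChoice}), we obtain
$$(\xi^\pm)^y\leq(u^\pm)^y+M(3K)^d\delta^\gamma\leq(u^\pm)^y+M/L.$$
We sum over $y\in V$ and recall that $\Psi(\xi)\geq1$. This yields
\begin{equation}\label{eqSplitPotential}
\Psi(\xi^-)+\Psi(\xi^+)\leq(1+\eta)\Psi(\xi),\qquad\text{where }\ \eta:=\frac{(2M+1)|V|}{L}.
\end{equation}

\paragraph{A randomly picked branch.}
We follow a single cell through the construction, beginning with $\R^d$. When the current cell is split, we move to $c^\pm$ with probability
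$$\frac{\Psi(\xi^\pm)}{\Psi(\xi^-)+\Psi(\xi^+)}.$$
Let $P(c)$ be the probability that this branch visits $c$. We claim that if $c$ has $h$ ancestors and is present at some moment of stage $t$, then
\begin{equation}\label{eqBranch}
P(c)\geq\frac{\Psi(\xi(c,t))}{|V|\,2^{\tau t}\,(1+\eta)^h}.
\end{equation}
At time $0$ this holds because all loads are at most $1$, so that $\Psi\leq|V|$. Under [LD1] the right-hand side does not increase, by (\ref{eqScaling}). Under [LD2] the inequality passes from a cell to both of its parts, by (\ref{eqSplitPotential}). This proves (\ref{eqBranch}).

Since $h\leq2MT$ and $T\leq C_3L$, we have $(1+\eta)^h\leq e^{2MT\eta}\leq C_4$. By (\ref{eqBranch}), each cell present at the end of stage $t$ is visited with probability at least $(C_4|V|2^{\tau t})^{-1}$. These probabilities add up to $1$. Hence
\begin{equation}\label{eqCells}
\text{at the end of stage $t$ there are at most $C_4|V|\,2^{\tau t}$ cells.}
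\end{equation}
For $t=T$, together with (\ref{eqT}), this is the size bound of Theorem \ref{thmMain}(a). Taking $k=d$ also gives $\beta_d\leq\tau_d$. The proofs of Theorems \ref{thmMain} and \ref{thmTiling} are complete.\hfill$\Box$

\begin{remark}
The size of a BSP is sometimes measured by the number of fragments of the objects. Our upper bound holds for this measure as well. A cell present in stage $t$ has loads at most $3K$ and so meets at most $1+3M2^{T-t}$ boxes. By (\ref{eqCells}) and $\tau\geq1$, the number of pairs consisting of a cell of any generation and a box meeting it is $O(T2^{\tau T})$.
\end{remark}

\appendix
\section{Proof of Proposition \ref{propTau}}

Let $\mathcal H$ be admissible and non-empty. Call $p\in[0,\infty)^d$ a cover if $\sum_{i\in A}p_i\geq1$ for all $A\in\mathcal H$. Every fractional matching supported in $\mathcal H$ then satisfies
$$|y|\leq\sum_ip_i\,y(i)\leq\sum_ip_i.$$
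Let $s$ be the least size of a member of $\mathcal H$. The indicator of a smallest member is a cover, and so is the constant $1/s$. Thus
\begin{equation}\label{eqMin}
|y|\leq\min\{s,d/s\}.
\end{equation}
This gives $\tau_d\leq\sqrt d$, and $\tau_{d,k}\leq d/(d-k)$ for $k<d$. For $d=q^2+q+1$ it gives $\tau_d\leq\max\{q,d/(q+1)\}=d/(q+1)$. It also gives the upper bounds in the table for $d=2,3,6,7$.

For $d=4,5$, inequality (\ref{eqMin}) leaves only the case $s=2$. The two-element members of $\mathcal H$ then form a triangle or a star. For a triangle, every member contains two of its vertices, so there is a cover of total weight $3/2$. For a star with $r$ leaves, every other member has at least three elements and contains the center or all leaves. A cover is obtained by giving the center, each leaf and each remaining point the respective weights
$$\big(\tfrac12,\tfrac12,\tfrac14\big)\ \text{ if }r=1,\qquad\big(\tfrac35,\tfrac25,\tfrac15\big)\ \text{ if }r=2,\qquad\big(1-\tfrac1r,\tfrac1r,0\big)\ \text{ if }r\geq3.$$
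In the last case we use that there is at most one remaining point. The total weights are $\frac32,\frac85,\frac53$ for $d=4$ and $\frac74,\frac95,\frac53,\frac74$ for $d=5$.

The examples of Subsection \ref{subsExamples}, together with $\tau_{d,k}\geq1$ and monotonicity in $k$, provide the matching lower bounds. Finally, $\tau_d$ is non-decreasing in $d$, and the ratio of consecutive primes tends to $1$. The projective planes therefore show that $\tau_d/\sqrt d\to1$.\hfill$\Box$

\begin{thebibliography}{99}\small

\bibitem{AKK} A. Ambainis, M. Kokainis and R. Kothari: Nearly optimal separations between communication (or query) complexity and partitions, Proc. 31st Computational Complexity Conference (2016).

\bibitem{AGM} A. Atserias, M. Grohe and D. Marx: Size bounds and query plans for relational joins, SIAM J. Comput. \textbf{42} (2013).

\bibitem{BKKK} M. de Berg, D. Kar, A. Khan and R. Kundu: On linear-size guillotine-separable subsets of fat convex objects, disks, and squares, arXiv:2607.24147 (2026).

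\bibitem{Chan} T. M. Chan: Klee's measure problem made easy, Proc. 54th IEEE Symposium on Foundations of Computer Science (2013).

\bibitem{Chazelle} B. Chazelle: Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm, SIAM J. Comput. \textbf{13} (1984).

\bibitem{DMS} A. Dumitrescu, J. S. B. Mitchell and M. Sharir: Binary space partitions for axis-parallel segments, rectangles, and hyperrectangles, Discrete Comput. Geom. \textbf{31} (2004).

\bibitem{Finner} H. Finner: A generalization of H\"older's inequality and some probability inequalities, Ann. Probab. \textbf{20} (1992).

\bibitem{Furedi} Z. F\"uredi: Matchings and covers in hypergraphs, Graphs Combin. \textbf{4} (1988).

\bibitem{GRR} R. Gajjala, R. Raman and S. Ray: Guillotine cuts for rectangle packings and independent sets, arXiv:2612.06102 (2026).

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson: Deterministic communication vs. partition number, SIAM J. Comput. \textbf{47} (2018).

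\bibitem{HW} D. Haussler and E. Welzl: $\varepsilon$-nets and simplex range queries, Discrete Comput. Geom. \textbf{2} (1987).

\bibitem{HST} J. Hershberger, S. Suri and C. D. T\'oth: Binary space partitions of orthogonal subdivisions, SIAM J. Comput. \textbf{34} (2005).

\bibitem{Mills} W. H. Mills: Covering designs I: coverings by a small number of blocks, Ars Combin. \textbf{8} (1979).

\bibitem{NPRR} H. Q. Ngo, E. Porat, C. R\'e and A. Rudra: Worst-case optimal join algorithms, J. ACM \textbf{65} (2018).

\bibitem{PY90} M. S. Paterson and F. F. Yao: Efficient binary space partitions for hidden-surface removal and solid modeling, Discrete Comput. Geom. \textbf{5} (1990).

\bibitem{PY92} M. S. Paterson and F. F. Yao: Optimal binary space partitions for orthogonal objects, J. Algorithms \textbf{13} (1992).

\bibitem{RT} G. Rote and R. F. Tichy: Quasi-Monte-Carlo methods and the dispersion of point sequences, Math. Comput. Modelling \textbf{23} (1996).

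\bibitem{ST} T. Schreiber and C. Th\"ale: Shape-driven nested Markov tessellations, arXiv:1101.5973 (2011).

\bibitem{Toth} C. D. T\'oth: Binary space partitions: recent developments, in: Combinatorial and Computational Geometry, MSRI Publ. \textbf{52}, Cambridge University Press (2005).

\end{thebibliography}

\end{document}
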